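# Birkhoff's conjecture in the planar circular restricted three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Birkhoff's 1915 conjecture for every mass ratio and every energy below the first Lagrange value. In each bounded component of the regularized energy surface, every Birkhoff retrograde orbit bounds a disk-like global surface of section. The proof uses neither convexity of the energy surface nor a computer. We show that an explicit solid torus contains all Birkhoff retrograde orbits, that contractible periodic orbits meeting it have Conley–Zehnder index at least 3, and that periodic orbits missing it link its core.

## 1. Introduction

Place a primary of mass $1-\mu$ at $0\in\mathbb C$ and one of mass $\mu$ at $1$. In rotating coordinates $q=x+iy=re^{i\theta}$, the satellite obeys
$$
\ddot q+2i\dot q=\nabla\Omega,\qquad |\dot q|^2=2\Omega-C,\qquad 
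\Omega=\frac{1-\mu}{r}+\frac{r^2}{2}+\mu\Big(\frac1{|1-q|}-1-x\Big).
$$
The energy is below the first Lagrange value exactly when $C>C_1(\mu):=2\min_{0<q<1}\Omega(q)$. In that case the regularized component $M$ of the energy surface around the origin is diffeomorphic to $\mathbb RP^3$. We allow every $\mu\in(0,1)$, so both primaries are covered.

A **Birkhoff retrograde orbit** is a collision-free orbit in $M$ such that, for some $t_1>0$,
$$
y(0)=y(t_1)=0,\qquad x(0)>0>x(t_1),\qquad \dot x(0)=\dot x(t_1)=0,\qquad y<0\text{ on }(0,t_1).
$$
By reflection in the $x$-axis it has period $2t_1$. Birkhoff [B] found such orbits by shooting and conjectured that they bound disk-like global surfaces of section.

A *2-disk* for a knot in $\mathbb RP^3$ is an immersed disk whose interior is embedded and whose boundary covers the knot twice. It is a *global surface of section* if its interior is transverse to the flow and every other orbit meets it in forward and backward time.

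**Theorem A.** *Let $0<\mu<1$ and $C>C_1(\mu)$. Then $M$ contains a Birkhoff retrograde orbit. Every such orbit is the binding of a rational open book decomposition of $M$ whose pages are 2-disks and global surfaces of section.*

### Previous results

Global surfaces of section were known in the following regimes.

* Very negative energies: Conley [C] and Kummer [K].
* A sufficiently small primary, with the smallness depending on the energy: McGehee [M] near the heavy primary, and Albers, Fish, Frauenfelder, Hofer and van Koert [AFFHK], together with [HS], near the light one.
* An energy window of width $10^{-6}$ near the heavier primary: Joung and van Koert [JK], with computer assistance.
* All subcritical energies, for $\mu$ sufficiently close to $1/2$ [LS1], for Hill's limiting problem [LS2], and for $\mu$ sufficiently close to $0$ or $1$ [LS3]. These three results are due to Liu and Salomão.

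Theorem A removes all restrictions on the mass ratio and the subcritical energy. Our estimates also hold at $C=C_1$. There they verify, for every mass ratio, the hypotheses of a criterion in the preprint [LS1]. This gives the following statement, previously known for $\mu$ near $0$, $1/2$ or $1$.

**Corollary B.** *For every $0<\mu<1$ and every energy slightly above the first Lagrange value, the regularized component $\mathbb RP^3\#\mathbb RP^3$ has a $3$–$2$–$3$ foliation in the sense of [LS1]. Its binding consists of two retrograde orbits and the Lyapunov orbit. Each of its two chambers contains infinitely many periodic orbits and infinitely many homoclinic orbits to the Lyapunov orbit.*

### Method

Write $\rho$ for the transverse rotation number of a contractible periodic orbit. The condition $\rho>1$ is equivalent to $\mu_{CZ}\ge3$. Theorem A uses two published results.

**Contact type** [AFKP]. *For $C>C_1$, the flow on $M$ is a reparametrized Reeb flow for the standard contact structure on $\mathbb RP^3$.*

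**Linking criterion** (Hryniewicz–Salomão [HS, Theorem 1.7]). *Consider a possibly degenerate Reeb flow on the standard $\mathbb RP^3$. Let $\gamma$ be a periodic orbit that bounds a 2-disk, has self-linking number $-1/2$, and satisfies $\rho(\gamma^2)>1$. Suppose that no contractible periodic orbit disjoint from $\gamma$ with $\rho=1$ is contractible in $\mathbb RP^3\setminus\gamma$. Then $\gamma$ binds a rational open book whose pages are disk-like global surfaces of section.*

The recent results above exclude all orbits with $\rho\le1$ by proving dynamical convexity. We show only that any such orbit links $\gamma$. Let $U\subset M$ be the set of states whose osculating Kepler ellipse is retrograde and has eccentricity at most $0.45$. This is a solid torus, and we prove three facts about it.

1. Every Birkhoff retrograde orbit lies in $U$ (Section 4).
2. Every contractible periodic orbit meeting $U$ has $\rho>1$ (Section 5).
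3. Outside $U$, an explicit angle increases along the flow (Section 6).

In particular, no index estimate is needed near the Lagrange point. We do not prove dynamical convexity or uniqueness of the retrograde orbit.

Throughout, $C\ge C_1$. Decimal bounds are rounded in the safe direction.

## 2. Normalization and tidal estimates

Put $\lambda=(1-\mu)/C$ and $\nu=(1-\mu)/C^{3/2}$, so that $\lambda^3=(1-\mu)\nu^2$. Measure length in units of $\lambda$ and time in units of $\nu$. The equations become
$$
\ddot q+2i\nu\dot q=\nabla\Big(\frac1r+T\Big),\qquad v^2:=|\dot q|^2=\frac2r-1+2T,\qquad T=\frac{\nu^2r^2}2+R,
$$
where, with $\Delta=|1-\lambda q|$ and Legendre polynomials $\mathsf P_j$,
$$
R=\frac{\mu\nu^2}{\lambda^2}\Big(\frac1\Delta-1-\lambda x\Big)=\mu\nu^2\sum_{j\ge2}\lambda^{j-2}r^j\mathsf P_j(\cos\theta).
$$
A subscript $0$ denotes restriction to the positive $x$-axis:
$$
R_0=\frac{\mu\nu^2r^2}{1-\lambda r},\qquad T_0=\sum_{j\ge2}c_jr^j\quad(c_j>0),\qquad v_0^2=\frac2r-1+2T_0 .
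$$

By Laplace's formula, $r^j\mathsf P_j(\cos\theta)$ is the mean over $\phi\in[0,\pi]$ of $\zeta^j$, where $\zeta=x+iy\cos\phi$. The linear map $q\mapsto\zeta$ has norm at most $1$, and
$$
2|\zeta||\zeta_\theta|\le|\zeta|^2+|\zeta_\theta|^2=r^2(1+\cos^2\phi).
$$
Therefore
$$
|R|\le R_0\le\tfrac12rR_0',\qquad |\nabla R|\le R_0',\qquad |R_\theta|\le\tfrac34rR_0'. \tag{1}
$$

Since $C\ge C_1$, the convex function $v_0^2$ has a first zero $d\in(0,1/\lambda)$. The function $rv_0^2$ is also convex, so it decreases on $[0,d]$. By (1), $\partial_r(rv^2)\le(rv_0^2)'$. Thus the Hill region around the origin is star-shaped and lies in $\{r\le d\}$. When $C=C_1$, we let $M$ be the part of the level over this region. It contains the Lagrange point $q=d$.

Set
$$
r_1=\frac95,\qquad \kappa=\frac{R_0'(r_1)}{r_1},\qquad \varepsilon=\nu^2+\kappa,\qquad \varphi(\eta)=\frac{(1-\eta)^2(2+\eta)}{3\eta}.
$$
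The function $\varphi$ decreases on $(0,1]$.

**Lemma 1.**

(a) $2<d\le3$, $\nu^2\le1/27$, $\lambda\le1/3$, and $v^2\le\varphi(r/3)$ on $M$.

(b) $\varepsilon\le1/27$ and $\kappa\le\frac52\nu^2$.

(c) $r^2R_0'(r)\le4/5$ for $r\le d$.

*Proof.* (a) We have $2T_0(d)=1-2/d$ and $d^2T_0'(d)\le1$. Since $0<2T_0\le rT_0'$, it follows that $2<d\le3$. From $27(d-2)\le d^3$ we get $T_0(r)/r^2\le T_0(d)/d^2\le1/54$ for $r\le d$. This gives the other claims, because $\varphi(r/3)=2/r-1+r^2/27$.

(b) The minimum of $d^{j+1}/(d-2)$ over $d>2$ is $j2^j(1+1/j)^{j+1}$. Hence $2T_0(d)=1-2/d$ implies
$$
\sum_j jc_j\,2^{j+1}(1+1/j)^{j+1}\le1 .
$$
Since $\varepsilon=\sum jc_jr_1^{j-2}$, it suffices to check that $\frac{27}8(0.9)^{j-2}\le(1+1/j)^{j+1}$. This is immediate for $j=2,3,4$. For $j\ge5$ the left side is below $2.5$ and the right side is above $2.7$.

Next put $\beta=\lambda r_1$, so that
$$
\kappa=\mu\nu^2\,\frac{2-\beta}{(1-\beta)^2}. \tag{2}
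$$
Suppose $\kappa>\frac52\nu^2$. Then $\nu^2<2/189$, so $\beta^3<(1-\mu)/16$ and $\beta<0.4$. Inserting $\mu<1-16\beta^3$ in (2) gives the contradiction
$$
0>\tfrac12-4\beta+\tfrac52\beta^2+25\beta^3=(5\beta-1)^2(\beta+\tfrac12).
$$

(c) Put $b=\lambda d$ and $Y=\mu(2-b)/(1-b)^2$. Then $\nu^2d^3(1+Y)=d^2T_0'(d)\le1$, so $d^2R_0'(d)\le Y/(1+Y)$. Suppose $Y>4$. Then $b^3<(1-\mu)/5$, so $b<0.6$ and $\mu<1-5b^3$. This gives
$$
0>2-7b+4b^2+7b^3=(2b-1)^2+(1-3b+7b^3),
$$
which is impossible because the last bracket is at least $1-2/\sqrt7$. ∎

We will use the resulting numerical bounds
$$
\nu<0.1925,\qquad \kappa\le\tfrac5{189}<0.0265,\qquad \kappa<0.258\,\nu,\qquad 3\varepsilon<1.081\,\nu . \tag{3}
$$
For $r\le r_1$, (1) gives
$$
|R|\le\tfrac12\kappa r^2,\quad |\nabla R|\le\kappa r,\quad |R_\theta|\le\tfrac34\kappa r^2,\quad |T|\le\tfrac12\varepsilon r^2,\quad |\nabla T|\le\varepsilon r. \tag{4}
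$$
Finally, put $X=r^2v^2$. Then $X\le r(3-r)^2(6+r)/27$ on $M$, and hence
$$
X\le1.05,\qquad rX\le1.42,\qquad r^3v\le r^2(3-r)\le4. \tag{5}
$$
For the first two bounds, the maxima of the polynomials on $[0,3]$ occur at the positive roots of $2r^2+6r-9$ and $5r^2+15r-36$.

## 3. Kepler elements and regularization

### Kepler elements

Let $P=\dot q+i\nu q$ be the sidereal velocity relative to the primary. Write
$$
\dot q=(u+iw)e^{i\theta},\qquad P=(u+iV)e^{i\theta},\qquad V=w+\nu r .
$$
Then
$$
\dot u=\frac{V^2}r-\frac1{r^2}+R_r,\qquad \dot V=-\frac{uV}r+\frac{R_\theta}r. \tag{6}
$$
Define
$$
h=-rV,\qquad \ell=-rw=h+\nu r^2,\qquad \alpha=\frac2r-|P|^2,\qquad E=ihP-\frac qr,\qquad e=|E|.
$$
Thus $h$ is the clockwise angular momentum, $E$ is the Runge–Lenz vector, and $e$ is the eccentricity. If $h>0$, then $\theta$ decreases.

The energy relation reads $\alpha=1+2\nu h-2R$. With $\varpi=\arg E$ and $f=\varpi-\theta$, we have
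$$
e\cos f=\frac{h^2}r-1,\qquad e\sin f=hu,\qquad 1-e^2=h^2\alpha. \tag{7}
$$
Differentiation gives
$$
\dot h=-R_\theta,\qquad \dot E=-i\nu E+i(h\nabla R-R_\theta P), \tag{8}
$$
$$
e\dot e=h\Big[e\sin f\,R_r+(\alpha r-1-e\cos f)\frac{R_\theta}r\Big]. \tag{9}
$$

Let $\mathcal N\subset M$ be the set of non-collision states with $h\ge\sqrt{r/5}$. By (7), a state with $h>0$ belongs to $\mathcal N$ if $e\le4/5$ or if $r\le h^2$.

**Lemma 2.**

(a) On $\mathcal N$ we have $r<r_1$ and $\alpha\ge1$. In particular $h^2\le1-e^2$.

(b) Let $h>0$. If $e\le0.8$ then $h>0.54$. If $e\le0.68$ then $h>0.65$.

(c) The map $(\theta,E)$ is a homeomorphism from $\{h>0,\ e\le4/5\}\subset M$ onto $S^1\times\{|E|\le4/5\}$.

*Proof.* (a) By (3), $\kappa r_1^{3/2}<2\nu/\sqrt5$. Suppose $r\ge r_1$. Then
$$
rv^2\ge\frac{\ell^2}r\ge\frac15+\frac{2\nu}{\sqrt5}r_1^{3/2}+\nu^2r_1^3>\frac15+\varepsilon r_1^3\ge r_1v_0(r_1)^2,
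$$
which contradicts the monotonicity of $rv_0^2$. So $r<r_1$, and $\alpha-1\ge2\nu\sqrt{r/5}-\kappa r^2\ge0$.

(b) Both bounds follow from
$$
1-e^2\le h^2\big(1+2\nu h+3.24(\tfrac1{27}-\nu^2)\big)\le h^2\big(1.12+h^2/3.24\big).
$$

(c) Given $(\theta,E)$, put $b=1+\operatorname{Re}(Ee^{-i\theta})\ge1-e\ge1/5$. By (7), the state is determined by $r$, with $h=\sqrt{br}$. The energy relation becomes
$$
br\big(1+2\nu\sqrt{br}-2R\big)=1-e^2 .
$$
By (4), the left side has positive $r$-derivative on $[0,r_1]$. It vanishes at $0$, and at $r_1$ it is at least $br_1\ge1-e^2$. So there is exactly one solution, and it depends continuously on $(\theta,E)$. ∎

In particular, $U=\{h>0,\ e\le0.45\}$ is a solid torus.

### Levi-Civita coordinates

Put $q=z^2$ and $dt=2r\,d\tau$. Along orbits, a prime denotes $d/d\tau$. Then $z'=z(u+iw)$ and
$$
z''+iBz'=\nabla_zW,\qquad |z'|^2=2W,\qquad B=4\nu r,\qquad W=1-\frac r2+rT. \tag{10}
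$$
This flow lives on a double cover $\Sigma$ of $M$. The map $(z,z')\mapsto(z\sqrt{1-2T},z')$ identifies $\Sigma$ with a round 3-sphere and commutes with the antipodal map. It is a homeomorphism, and a diffeomorphism if $C>C_1$. Contractible periodic orbits in $M$ lift to closed orbits in $\Sigma$. Equilibria are not counted as closed orbits.

Where $z'\ne0$, write $z'=\sigma e^{i\psi}$ and introduce the time
$$
ds=\frac{d\tau}{\sigma^2}=\frac{dt}{2X}.
$$
Put $g=1-2(rT)_r$. From (10),
$$
p:=-\frac{d\psi}{ds}=g\ell-2ruR_\theta+4\nu X .
$$
We also set $k=p-2\nu X$.

**Lemma 3.** *On $\mathcal N$,*
$$
k\ge h+1.8\,\nu X,\qquad 0<p<1.84,\qquad \Big|\frac{de}{ds}\Big|\le0.132\,h,\qquad \Big|\frac{de}{d\psi}\Big|\le0.101 .
$$
The function $e$ is Lipschitz along orbits, and the last two bounds hold almost everywhere.

*Proof.* Since $\ell^2+r^2u^2=X$, (4) gives $2|(rT)_r\ell+ruR_\theta|\le3\varepsilon r^2\sqrt X$. Hence
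$$
k\ge h+2\nu X-\nu r^2(1.081\sqrt X-1).
$$
If the last bracket is positive, we use (5), $\sqrt X\le(1+X)/2$ and $X^3\ge3X-2$ to get
$$
r^2(1.081\sqrt X-1)\le\frac{1.092X-0.928}{X^2}\le\frac{0.6X-0.4}{X^2}\le\frac X5 .
$$
This proves the first bound, and therefore $p\ge h+3.8\nu X>0$.

Separating the term $\nu^2r^2/2$ from $T$ gives in the same way
$$
p\le\sqrt X\big(1+3(\kappa-\nu^2)r^2\big)+4\nu X .
$$
If $\kappa\le\nu^2$, this is at most $1.025+4.2\nu<1.84$. Otherwise Lemma 1(b) gives $\nu<0.137$ and $\kappa-\nu^2\le\frac35\kappa\le\frac1{63}$, so $p<1.77$.

By (7), $\alpha r=(1-e^2)/(1+e\cos f)$, so $|\alpha r-1|\le e$. Thus (9) gives $|\dot e|\le h(|\nabla R|+|R_\theta|/r)\le\frac74\kappa hr$, and
$$
|de/ds|\le3.5\,\kappa h\,rX\le0.132\,h.
$$
Finally, since $h\le1$,
$$
\Big|\frac{de}{d\psi}\Big|\le\frac{3.5\,\kappa rX}{1+3.8\nu X}=3.5\Big(\frac1{\kappa rX}+\frac{3.8\nu}{\kappa r}\Big)^{-1}\le\frac{3.5}{26.57+8.18}<0.101. \qquad∎
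$$

## 4. Retrograde orbits lie in $U$

Write $R_\theta=-yG$. Using $\Delta^2=1+\lambda^2r^2-2\lambda x$, we have
$$
G=\frac{\mu\nu^2}\lambda\big(\Delta^{-3}-1\big),\qquad R_x=\frac{\mu\nu^2}\lambda\Big(\frac1{2\Delta}+\frac{1-\lambda^2r^2}{2\Delta^3}-1\Big).
$$
For fixed $r$, both expressions are increasing and convex in $x$, and both are negative at $x=0$. Also $\Delta^{-j}\ge1+j(\lambda x-\lambda^2r^2/2)$. It follows that for $x\ge0$,
$$
R_x\le\frac xrR_0'(r),\qquad R_x,\,G\ge-\tfrac32\mu\nu^2\lambda r^2, \tag{11}
$$
and that for $x\le0$,
$$
\mu\nu^2\big(2x-\tfrac32\lambda r^2\big)\le R_x<0,\qquad \mu\nu^2\big(3x-\tfrac32\lambda r^2\big)\le G<0. \tag{12}
$$

**Lemma 4.** *Suppose $h>0$ and $e\ge0.29$.*

(a) *If $f\in\pi\mathbb Z$, then $\dot f>0$.*

(b) *If $\varpi\in\pi\mathbb Z$, then $\dot\varpi<0$.*

*Proof.* (a) Here $u=0$ and $r^2\dot u=e\cos f+r^2R_r$. By (7), it suffices to show that $r^2|R_r|<e$. If $e\le4/5$, then $r<r_1$ and $r^2|R_r|\le\kappa r_1^3<0.16$. If $e>4/5$, apply Lemma 1(c).

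(b) Here $E=\pm e$ is real, so $P_x=y/(rh)$. By (8),
$$
\operatorname{Im}\dot E=-\nu E+F,\qquad F=hR_x+\frac{y^2}{rh}G .
$$
We must show that $F<\nu e$ when $E=e$, and that $-F<\nu e$ when $E=-e$.

If $Ex\ge0$, then $r\le h^2$ by (7). Lemma 2(a) applies, and
$$
\tfrac54\kappa h^3\le\tfrac54(0.258)(1-0.29^2)^{3/2}\nu<0.29\,\nu. \tag{13}
$$
Also, (2) gives $\mu\nu^2\le\frac\kappa2(1-1.8\lambda)$. There are four cases.

* **$E=e$ and $x\le0$.** Then $F<0$ by (12).

* **$E=e$ and $x>0$.** By (11) and (4), $F\le\kappa h^3(\cos\theta+\frac34|\sin\theta|)\le\frac54\kappa h^3$. Apply (13).

* **$E=-e$ and $x\le0$.** By (12) and $r\le h^2\le1$,
$$
-F\le\mu\nu^2h^3\big(|\cos\theta|(5-3\cos^2\theta)+3\lambda\big)\le\tfrac\kappa2h^3(1-1.8\lambda)(\tfrac52+3\lambda)\le\tfrac54\kappa h^3 .
$$
Apply (13).

* **$E=-e$ and $x>0$.** Since $h>0$, we have $|P|\le v$. So both $h$ and $y^2/(rh)=|yP_x|$ are at most $rv$. By (11) and (5),
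$$
-F\le3\mu\nu^2\lambda r^3v\le6\kappa\lambda(1-1.8\lambda)\le\tfrac56\kappa<0.29\,\nu. \qquad∎
$$

**Proposition 5.** *Every Birkhoff retrograde orbit lies in $U$.*

*Proof.* On $[0,t_1]$, let $\theta$ run from $0$ to $-\pi$. At both endpoints $u=0$, so $E$ is real. Wherever $h>0$, we take
$$
\psi=\tfrac12\theta+\arg(u+iw)\in(-\tfrac{3\pi}2,0),\qquad \arg(u+iw)\in(-\pi,0).
$$

*Step 1: $h>0$ from the first crossing of the $y$-axis onward.* Let $t_0$ be the first time at which $x=0$. We use Birkhoff's monotone quantity. By (11), on $[0,t_0]$,
$$
\frac d{dt}(\dot x-2\nu y)=-\frac x{r^3}+\nu^2x+R_x\le\frac xr\Big(T_0'-\frac1{r^2}\Big)\le0 .
$$
Hence $P_x=\dot x-\nu y\le\nu y<0$ on $(0,t_0]$. In particular $h(t_0)=yP_x>0$.

In the quadrant $x,y\le0$ we have $\dot h=yG\ge0$. So $h$ stays positive and $\theta$ keeps decreasing until time $t_1$.

*Step 2: $h>0$ on all of $[0,t_1]$.* Otherwise let $t_2<t_0$ be the last zero of $h$. There $E=-e^{i\theta}$, so $e=1$, and we take $f=\pi$ and $\varpi=\theta+\pi$.

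If $t_2>0$, then $\varpi(t_2)<\pi$, and $u(t_2)<0$ because $P_x=u\cos\theta<0$. If $t_2=0$, then $P=0$, so $\dot\varpi=-\nu$, and $\dot u<0$ by Lemma 1(c). In either case $f>\pi$ and $\varpi<\pi$ just after $t_2$.

Suppose $e\ge0.29$ on $(t_2,t_1]$. Lemma 4 gives $f(t_1)\ge2\pi$ and $\varpi(t_1)\le0$. This contradicts $f(t_1)=\varpi(t_1)+\pi$. So $e<0.29$ at some time in $(t_2,t_1]$.

Consider the maximal subinterval of $(t_2,t_1]$ around that time on which $e<0.8$. On it, $\psi$ is monotone and $e\le0.29+0.101\cdot\frac{3\pi}2<0.77$, by Lemma 3. Hence this subinterval is all of $(t_2,t_1]$, which contradicts $e(t_2)=1$.

*Step 3: the eccentricity bound.* Suppose $e\ge0.29$ on $[0,t_1]$. By Lemma 4, $f$ increases by at least $\pi$ and $\varpi$ decreases by at least $\pi$. But $f-\varpi=-\theta$ increases by exactly $\pi$. So $e<0.29$ at some time.

As in Step 2, $e<0.77$ and $\psi$ is monotone on all of $[0,t_1]$. Since $\psi$ runs from $-\pi/2$ to $-\pi$, we get $e<0.29+0.101\cdot\frac\pi2<0.45$. The other half of the orbit follows by symmetry. ∎

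The same estimates give a short proof of Birkhoff's existence theorem.

**Proposition 6.** *A Birkhoff retrograde orbit exists.*

*Proof.* Using Lemma 2(c), start at $\theta=0$ with $E=E_0\in[-0.48,0.48]$. While $\theta\ge-\pi$ and $e<0.8$, the angle $\psi$ changes by less than $\pi$, so $e<0.48+0.101\pi<0.798$. Thus the orbit reaches $\theta=-\pi$ transversally, at a time $t_1$ that is continuous in $E_0$.

Let $|E_0|=0.48$, and suppose that $e=0.29$ at some time in $[0,t_1]$. At that time $|u/w|\le|u/V|\le e/\sqrt{1-e^2}<0.304$, by (7). So $\psi$ has changed by less than $\frac\pi2+0.304$, and $e$ by less than $0.19$. This is a contradiction.

Lemma 4 therefore applies throughout $[0,t_1]$ and gives $f(0)<f(t_1)<f(0)+\pi$. Hence $u(t_1)>0$ for $E_0=0.48$ and $u(t_1)<0$ for $E_0=-0.48$. Some intermediate $E_0$ gives $u(t_1)=0$. ∎

## 5. Orbits meeting $U$ have rotation number greater than one

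We recall the standard relation between $\rho$ and conjugate points. Along a closed orbit in $\Sigma$, take a solution $\delta$ of the linearized equation that is tangent to $\Sigma$ and not parallel to the flow. Together with the flow direction it spans a Lagrangian plane. Over $j$ periods this path of planes has Maslov index $2j\rho+O(1)$. The same holds in the constant frame of $\mathbb R^4$, because the regular part of $\Sigma$ is simply connected.

The Hamiltonian of (10) is strictly convex in the momenta. So every crossing with the vertical plane $\{\delta z=0\}$ counts positively. Where $z'\ne0$, write $\delta z=(A+iN)e^{i\psi}$. There the crossings are simple and are exactly the zeros of $N$. We conclude:

> $2\rho$ is at least the asymptotic number of zeros of $N$ per period, counted where $z'\ne0$.

The next lemma is a convenient form of Hill's equation for the normal displacement. The subscripts $\parallel$ and $\perp$ denote derivatives in the directions $e^{i\psi}$ and $ie^{i\psi}$.

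**Lemma 7.** *The function $m=N/\sigma$ satisfies*
$$
\frac{d^2m}{ds^2}+Km=0,\qquad K=4k^2+\frac{X^2}{r^2}\big(8\nu\ell+W_{\parallel\parallel}-W_{\perp\perp}\big).
$$
*On $\{h>0,\ e\le4/5\}$ we have $K\ge4k^2-6.7\,\nu X\ge4h^2$.*

*Proof.* Equation (10) says that $\sigma'=W_\parallel$ and $W_\perp=\sigma(\psi'+B)$. The linearized energy relation and the normal component of the linearized equation are
$$
\sigma(A'-\psi'N)=W_\parallel A+W_\perp N,
$$
$$
(N'+\psi'A)'+(\psi'+B)(A'-\psi'N)+\sigma(B_\parallel A+B_\perp N)=W_{\parallel\perp}A+W_{\perp\perp}N .
$$
Eliminate $A'$. The coefficient of $A$ then vanishes, because $(A,N)=(\sigma,0)$ is a solution. We obtain $N''+\Theta N=0$, where
$$
\Theta=3\psi'^2+3B\psi'+B^2+\sigma B_\perp-W_{\perp\perp}.
$$
Thus $m$ satisfies the stated equation with $K=\sigma^4(\Theta+\sigma''/\sigma)$. The formula for $K$ follows from
$$
\frac{\sigma''}\sigma=W_{\parallel\parallel}+\psi'(\psi'+B),\qquad \sigma^2(2\psi'+B)=-2k,\qquad \sigma B_\perp=8\nu\ell,\qquad \sigma^2=\frac Xr .
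$$

For the estimate we use Wirtinger derivatives. We have $W_{zz}=r(6T_q+4qT_{qq})$, with $|T_q|\le\varepsilon r/2$ and $|T_{qq}|=\frac34\mu\nu^2\Delta^{-3}$. Hence
$$
|W_{\parallel\parallel}-W_{\perp\perp}|\le4|W_{zz}|\le12r^2\big(\varepsilon+\mu\nu^2\Delta^{-3}\big).
$$
Since $\lambda\le1/3$ and $r\le r_1$,
$$
\mu\nu^2\Delta^{-3}\le\frac{R_0'(r)/r}{(1-\lambda r)(2-\lambda r)}\le\frac{9\kappa}{(3-r)(6-r)}.
$$
Therefore
$$
12\mu\nu^2\Delta^{-3}X\le4\kappa\,r(3-r)\frac{6+r}{6-r}\le9\cdot\frac{13}7\kappa\le4.32\,\nu .
$$
Next, $\ell\ge h>0.54$, $12\varepsilon\le4.33\nu$ and $r^{-1}-r^{-3}\le0.385$. So (5) gives
$$
X\Big(12\varepsilon-\frac{8\nu\ell}{r^2}\Big)\le\nu\big(0.01X+4.32\,rX(r^{-1}-r^{-3})\big)\le2.38\,\nu .
$$
Together these give $K\ge4k^2-6.7\nu X$. By Lemma 3, this is at least $4h^2+(14.4h-6.7)\nu X\ge4h^2$. ∎

Let $\widetilde U\subset\Sigma$ be the preimage of $U$.

**Proposition 8.** *Every closed orbit $\Gamma\subset\Sigma$ that meets $\widetilde U$ has $\rho(\Gamma)>1$.*

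*Proof.* On the compact set $\{h>0,\ e\le0.8\}$, define the Prüfer angle $\chi=\arg(m_s+2ihm)$. Then
$$
\chi_s=2h\cos^2\chi+\frac K{2h}\sin^2\chi+\frac{h_s}h\sin\chi\cos\chi .
$$
We have $|h_s|=2X|R_\theta|\le1.5\kappa r^2X\le0.102$. By Lemmas 2, 3 and 7,
$$
\chi_s\ge2h-\frac{0.051}h\ge1.82\,h,\qquad\text{and so}\qquad \Big|\frac{de}{d\chi}\Big|\le0.073 .
$$
We distinguish three cases.

*Case 1: $\Gamma$ leaves $\{h>0,\ e<0.8\}$.* Each period contains an arc on which $e$ goes from $0.8$ to at most $0.45$ and back to $0.8$. On this arc $\chi$ increases by at least $0.7/0.073>3\pi$. So $N$ has at least three zeros per period, and $\rho\ge3/2$.

*Case 2: $\Gamma$ stays in that set and reaches $e=0.68$.* Then $\chi$ increases by at least $0.46/0.073>2\pi$ in each period, so $\rho>1$.

*Case 3: $e<0.68$ on $\Gamma$.* Then $h>0.65$. Put $Z=\nu X$. Since $p=k+2Z$ and $k\ge0.65+1.8Z$,
$$
K-1.84\,p\ge4k^2-1.84k-10.38Z\ge0.494-4.332Z+12.96Z^2>0 .
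$$
The last quadratic has negative discriminant. Since also $p<1.84$, the angle $\hat\chi=\arg(m_s+1.84\,im)$ satisfies
$$
\hat\chi_s=1.84\cos^2\hat\chi+\frac K{1.84}\sin^2\hat\chi>p=-\psi_s ,
$$
with a uniform margin along $\Gamma$. In one period $\psi$ decreases by a positive multiple of $2\pi$. Hence $\rho>1$. ∎

## 6. A monotone angle outside $U$

Consider the following function on $\Sigma$:
$$
a=(1+\nu r)z-iz'=z(S-iu),\qquad S:=1+V .
$$
Twice its argument plays the role of the mean longitude of perturbation theory. At collisions $|a|=\sqrt2$.

Put $D=S^2+u^2$ and $n=\nu r$. Away from collisions and zeros of $D$,
$$
(\arg a)'=w+\frac{2r(u\dot V-S\dot u)}D .
$$
Substituting (6), $2/r=\alpha+u^2+V^2$ and $\alpha=1-2nV-2R$ gives $(\arg a)'=Q/D$, where
$$
Q=(1-n)u^2+2uR_\theta+S\big[(1-3n)S+2n-2(rR)_r\big]. \tag{14}
$$
Since $S=1+n+w$ and $g=1-3n^2-2(rR)_r$, this can also be written as
$$
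Q=(1-n)u^2+2uR_\theta+S\big[g+(1-3n)w\big]. \tag{15}
$$

**Proposition 9.** *We have $Q>0$ at every point of $M\setminus U$ other than collisions and the Lagrange point.*

*Proof.* **The region $r\ge r_1$.** Define $\eta(r)>0$ by $\eta^2=2(rT_0)'$. Then $(rv_0^2)'=\eta^2-1$, so $\eta\le1$ on $(0,d]$. Equality occurs only when $r=d$ and $C=C_1$, which on $M$ means the Lagrange point.

Since $\eta(r)/r$ increases,
$$
rv_0^2=\int_r^d\big(1-\eta(\xi)^2\big)\,d\xi\le\int_r^{r/\eta(r)}\Big(1-\frac{\eta(r)^2\xi^2}{r^2}\Big)d\xi=r\,\varphi(\eta(r)).
$$
Lemma 1(a) also gives $v^2\le\varphi(3/5)$. Put $b=\max(\eta(r),3/5)<1$. Using (1), we obtain
$$
v^2\le\varphi(b),\qquad g\ge1-b^2,\qquad 3n^2\le b^2,\qquad 2|R_\theta|\le\tfrac34b^2 .
$$
In particular $n<1$ and $|1-3n|\le1$.

For $3/5\le b<1$ we have $\sqrt{\varphi(b)}\le1.21(1-b)$, so $S\ge1-v\ge0.86\,b$. We also have $1-b^2\ge2b\sqrt{\varphi(b)}$, since this is equivalent to $3-2b-b^2\ge0$. Applying Cauchy–Schwarz to $(u,w)$ in (15) gives
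$$
Q\ge Sg-v\sqrt{S^2+4R_\theta^2}\ge S\sqrt{\varphi(b)}\,\Big(2b-\sqrt{1+0.77\,b^2}\Big)>0 .
$$

**The region $r\le r_1$.** Suppose $Q\le0$. We show that the point lies in $U$. By (3),
$$
n<0.347,\qquad \kappa r^2\le0.465\,n,\qquad \kappa r^2\le0.086 .
$$
By (4), $2n-2(rR)_r\ge2n-3\kappa r^2\ge0.6\,n$.

If $S\ge0$, then $(1-3n)S\ge-0.24\,n$. This is clear for $n\le1/3$. For $n>1/3$ we have $r>\sqrt3$, so $v<0.52$ and $S<2$, while $3n-1\le0.12\,n$. Hence for $S\ge0$, (14) gives
$$
Q\ge(1-n)u^2+2uR_\theta+0.36\,nS\ge-\frac{R_\theta^2}{1-n}+0.36\,nS\ge n(0.36\,S-0.035). \tag{16}
$$

Thus $Q\le0$ forces $S<0.1$. So $V<-0.9$ and $h>0$. It follows that $\alpha-1\ge1.8n-\kappa r^2\ge0$, and then
$$
h\le1,\qquad r=\frac2{\alpha+|P|^2}<1.11,\qquad \alpha\le1+2\nu+\kappa r^2<1.44 .
$$
Put $\omega=\sqrt\alpha\in[1,1.2]$. By (7),
$$
\frac1{\sqrt{1-e^2}}=\frac{\alpha+|P|^2}{2\omega|V|}=1+J,\qquad J=\frac{(\omega-|V|)^2+u^2}{2\omega|V|}.
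$$
It suffices to prove $J\le0.111$, which gives $1-e^2>0.81$ and hence $e<0.45$.

If $0\le S<0.1$, the first inequality in (16) gives $|u|\le2|R_\theta|/(1-n)<0.2$. So $J\le(0.09+0.04)/1.8<0.111$.

If $S<0$, then (14) and (4) give
$$
0\ge Q\ge(1-3n)D-2n|S|-3\kappa r^2\sqrt D .
$$
Divide by $r$ and use $1/r=(\alpha+|P|^2)/2\ge1+|S|+D/2$, which also gives $r\le1$. We obtain
$$
\sqrt D\,\Big(0.422+\frac D2\Big)\le(0.385-D)\frac{|S|}{\sqrt D}+0.08 .
$$
If $D\ge0.221$, the left side exceeds $0.25$ and the right side is at most $0.244$. Hence $D<0.221$. Since $|V|=1+|S|$,
$$
J\le\frac{(\omega-1)^2+D}{2\omega}\le\frac{0.221\,\omega}{2\omega}<0.111. \qquad∎
$$

Let $\gamma$ be a Birkhoff retrograde orbit. Its preimage $\tilde\gamma\subset\Sigma$ is a single closed orbit that covers $\gamma$ twice.

**Corollary 10.** *Every closed orbit $\Gamma\subset\Sigma\setminus\widetilde U$ has nonzero linking number with $\tilde\gamma$.*

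*Proof.* If $D=0$ then $Q=0$. So by Proposition 9, $a$ has no zeros on $\Sigma\setminus\widetilde U$; at the Lagrange point $S=1+n\neq0$. The same proposition shows that $a$ has positive winding number along $\Gamma$. Thus $\Gamma$ is not null-homologous in $\Sigma\setminus\widetilde U$.

By Lemma 2(c), $\widetilde U$ is a solid torus with coordinates $(\arg z,E)$. By Proposition 5, $\tilde\gamma$ lies in $\widetilde U$ and is a graph over $\arg z$, so it generates $H_1(\widetilde U)$. By Alexander duality, linking with $\tilde\gamma$ is an isomorphism $H_1(\Sigma\setminus\widetilde U)\to\mathbb Z$. ∎

## 7. Proofs of the main results

Propositions 5 and 8 and Corollary 10 give the following.

**Theorem 11.** *Let $0<\mu<1$ and $C\ge C_1(\mu)$, and let $\gamma$ be a Birkhoff retrograde orbit. Then $\rho(\gamma^2)>1$. Every closed orbit in $\Sigma$ with $\rho\le1$ has nonzero linking number with $\tilde\gamma$.*

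*Proof of Theorem A.* Existence is Proposition 6. Let $\gamma$ be any Birkhoff retrograde orbit. We first check the known fact that $\gamma$ bounds a 2-disk and has self-linking number $-1/2$ (compare [HS, §1.3]).

By Lemma 3, $\psi$ decreases monotonically by $2\pi$ along $\tilde\gamma$. So $\tilde\gamma$ is a graph $z=z(\psi)$ in the standard solid torus $\{z'\ne0\}$. It is therefore equivariantly isotopic to the core $\{z=0\}$. Hence $\tilde\gamma$ is unknotted and $\gamma$ bounds a 2-disk.

The vector $(\delta z,\delta z')=(0,iz')$ and the flow direction span a loop of Lagrangian planes along $\tilde\gamma$. Each of these planes meets the vertical in a line, so the loop has Maslov index zero. This vector therefore represents the global framing of the contact structure.

The corresponding push-off of $\tilde\gamma$ is the graph $z(\psi-\epsilon)$. To first order, its difference from $z(\psi)$ is a nonzero real multiple of $z'$, which winds once. So $\operatorname{sl}(\tilde\gamma)=\pm1$. Bennequin's inequality gives $\operatorname{sl}(\tilde\gamma)=-1$, and hence $\operatorname{sl}(\gamma)=-1/2$.

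By Theorem 11, $\rho(\gamma^2)>1$. A periodic orbit that is contractible in $M\setminus\gamma$ lifts to a closed orbit having zero linking number with $\tilde\gamma$. By Theorem 11 it has $\rho>1$. The contact type theorem and the linking criterion now give the open book. ∎

*Proof of Corollary B.* The criterion in [LS1, §1.3] gives the stated conclusions for a mass ratio $\mu$, provided that two conditions hold in both chambers of the critical level:

* The double cover of the retrograde orbit obtained by Birkhoff's shooting method has Conley–Zehnder index at least $3$.
* No contractible periodic orbit below a certain action has $\rho=1$ and zero linking number with that orbit.

Both conditions follow from Theorem 11 at $C=C_1$, applied to $\mu$ and to $1-\mu$. ∎
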